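\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caB}{\mathcal{B}}
\newcommand{\caC}{\mathcal{C}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caN}{\mathcal{N}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\pf}{\noindent{\bf Proof.} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
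\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[smoothness for arbitrary symmetric subgroups]
{Smoothness and rational smoothness of orbit closures for an arbitrary symmetric subgroup in the flag variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Springer's necessary condition for rational smoothness of a symmetric orbit closure in the flag variety, imposed at all torus-fixed points, is sufficient for every symmetric pair and every isogeny class. It is equivalent to the symmetry of a polynomial that counts orbits. A rationally smooth closure is smooth exactly when its fixed loci of rank two are smooth. We deduce explicit classifications for all simply laced groups and all classical groups of equal rank.
\end{abstract}

\maketitle

Let $G$ be a connected complex semisimple group with an involution $\theta$, let $G_\R$ be the corresponding real form, and let $\caB$ be the flag variety of $G$. The group $G^\theta$ has finitely many orbits on $\caB$, and the singularities of their closures govern the characters of Harish-Chandra modules for $G_\R$ \cite{LV}. We ask which closures are smooth and which are rationally smooth.

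For complex $G_\R$ this is a question about Schubert varieties. Carrell and Peterson \cite{C} showed that a Schubert variety is rationally smooth exactly when its Bruhat graph is regular, or equivalently when its Poincar\'e polynomial is palindromic. For general $G_\R$, Springer \cite{S} and Brion \cite{B1} found a necessary condition of the same kind. Brion also gave a sufficient condition at a torus-fixed point, but it assumes that a punctured neighborhood of the point is rationally smooth. For Schubert varieties induction supplies this, because every cell contains a fixed point. An orbit of $G^\theta$ usually contains no point fixed by a maximal torus of $G^\theta$, and the induction breaks down.

Sufficiency has accordingly been proved in particular cases. Hultman \cite{H} treated the groups in which every orbit does contain a fixed point: the complex groups, $\SU^*(2n)$, $\SO(2n-1,1)$ and $E_{6(-26)}$. McGovern treated $\U(p,q)$ \cite{M1} and $\GL(n,\R)$ \cite{M3}, and McGovern and Trapa treated $\Sp(p,q)$ and $\SO^*(2n)$ \cite{MT}. These last arguments go through pattern avoidance, one family at a time; see also \cite{M2}, and \cite{M4} for a survey of the classical groups. In \cite{M1} and \cite{MT} the rationally smooth closures turn out to be smooth supports of derived functor modules. McGovern and Trapa point out that $\Sp(2n,\R)$ and $\SO(p,q)$ behave differently, with answers that depend on isogeny.

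Our main results, Theorems \ref{t:rs} and \ref{t:smooth}, make no assumption on $(G,\theta)$. The first says that Springer's condition is always sufficient, and extends both global criteria of Carrell and Peterson. The second says that the difference between smoothness and rational smoothness is detected in rank two. It yields the exact list of groups for which the two notions agree (Corollary \ref{c:list}). We then turn to explicit classifications. Theorem \ref{t:ade} extends the geometric description in \cite{M1} and \cite{MT}, with a single proof, to $\SO(2p,2q)$, to $F_{4(-20)}$ and to all equal rank forms of $E_6$, $E_7$ and $E_8$. Theorems \ref{t:sp} and \ref{t:so} give the lists for $\Sp(2n,\R)$ and $\SO(2p,2q+1)$, where further families appear. The lists are stated in terms of flags, and we do not translate them into the clans of \cite{M4}. For split $F_4$ and for groups of unequal rank we give the criteria but no lists. All the results are global: we do not determine singular loci.

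Several ideas come from elsewhere. Equivariant multiplicities are used as in \cite{A}, \cite{B1}, \cite{B2}, \cite{JW} and \cite{K}. The combination of parity vanishing with localization in codimension one is familiar from \cite{FW} and \cite{JMW}, and Lemma \ref{l:free} is akin to the faithfulness theorems of \cite{BV} and \cite{LR}. Fixed loci of subtori play the part of patterns, as in \cite{BB}. Theorem \ref{t:smooth} is modeled on results for Schubert varieties in \cite{BP} and \cite{CK}.

\section{preliminaries}\label{s:prelim}

Let $K$ be the identity component of $G^\theta$. Its orbits on $\caB$ do not depend on the isogeny class of $G$. Throughout, $X$ is a nonempty reduced closed $K$-stable subvariety of $\caB$ of pure dimension $d$. We allow $X$ to be reducible, so that the closure of an orbit of $G^\theta$ is included, whatever the isogeny class. Cohomology has rational coefficients.

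We recall some facts from \cite{RS}. For a set $J$ of simple roots let $\pi_J:\caB\to\caP_J$ be the projection to the partial flag variety. A $K$ orbit $\caO$ determines an involution $\theta_\caO$ of the abstract root system. The stabilizer of a point of $\caO$ is the semidirect product of a diagonalizable group and a unipotent group, and its rank $s(\caO)$ is the dimension of the fixed space of $\theta_\caO$. A simple root $\alpha$ is an \emph{ascent} of $\caO$ if the dense orbit $s_\alpha\cdot\caO$ in $\pi_\alpha^{-1}\pi_\alpha(\caO)$ differs from $\caO$. This happens in two cases.
\begin{itemize}
\item The root $\alpha$ is complex and $\theta_\caO\alpha>0$. Then $\pi_\alpha^{-1}\pi_\alpha(\caO)=\caO\cup s_\alpha\cdot\caO$, and the new involution is $s_\alpha\theta_\caO s_\alpha$.
\item The root $\alpha$ is noncompact imaginary. Then $s_\alpha\cdot\caO$ omits two points of each fiber that it meets, and the new involution is $s_\alpha\theta_\caO$. Every orbit for which $\alpha$ is real arises in this way.
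\end{itemize}
Every orbit is reached from a closed one by a sequence of ascents. Fix a maximal torus $T$ of $K$, let $\caB_K$ be the flag variety of $K$, and put
\[
l(\caO)=\dim\caO-\dim\caB_K,\qquad r(\caO)=\dim T-s(\caO).
\]
In the \emph{equal rank} case, where $T$ is maximal in $G$, the involution $\theta_\caO$ lies in the Weyl group $W$, and its Coxeter length satisfies
\begin{equation}\label{e:length}
2l(\caO)=\ell(\theta_\caO)+r(\caO).
\end{equation}

The centralizer of $T$ is a maximal torus of $G$, so $\caB^T$ is finite. For a subtorus $S\subset T$, the components of $\caB^S$ are copies of the flag variety of $L=Z_G(S)$, and $X^S$ is stable under the connected group $K\cap L$. If $S$ has codimension at most $k$, we call a connected component of $X^S$ a \emph{locus of rank $k$} of $X$. The letter $T'$ always denotes a subtorus of codimension one. In a connected projective $T$-variety any two fixed points are joined by a chain of $T$-stable curves. A rationally smooth variety is locally analytically irreducible, so it is irreducible if it is connected.

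\begin{theorem}[{\cite[\S1]{B1}}]\label{t:borel}
If $X$ is rationally smooth, then so is $X^S$ for every subtorus $S$, and $d=\sum_{T'}\dim_xX^{T'}$ for every $x\in X^T$.
\end{theorem}

If $Z_G(T')$ is not a torus, its derived group has real form locally isomorphic to $\SU(2)$, $\SL(2,\R)$, $\SL(2,\C)$ or $\SL(3,\R)$. In the first three cases a locus of rank one is a point, $\mathbb{P}^1$ or $\mathbb{P}^1\times\mathbb{P}^1$. In the last there are four orbits on the flags in $\mathbb{P}^2$. Their closures are the whole flag variety, the surface $D_1$ where the point lies on the invariant conic, the surface $D_2$ where the line is tangent to it, and $D_1\cap D_2\simeq\mathbb{P}^1$. Each $D_i$ is a $\mathbb{P}^1$-bundle over $\mathbb{P}^1$. So the only singular locus of rank one is $D_1\cup D_2$.

For $x\in X^T$ define, using Zariski tangent spaces of reduced varieties,
\[
E_x=\bigoplus_{T'}T_x(X^{T'})\subset T_x\caB,\qquad \deg_xX=\dim E_x .
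\]
In equal rank $x$ lies in a closed orbit, and $\deg_xX$ counts the $T$-stable curves of $X$ through $x$. It is then $\dim\caB_K$ plus the number of positive noncompact roots whose Cayley transform of $Kx$ lies in $X$. So Springer's obstruction, as used in \cite{MT}, is the inequality $\deg_xX>d$.

Let $R=H_T^\bullet(\mathrm{pt})$. The equivariant multiplicities $e_x(X)$ are defined by $[X]=\sum_{x\in X^T}e_x(X)[x]$ in equivariant homology tensored with the fraction field of $R$. The next lemma is essentially in \cite{B1}.

\begin{lemma}\label{l:deg}
We have $\deg_xX\geq d$. If equality holds, then every $X^{T'}$ is smooth at $x$, and $e_x(X)$ is a positive integer $m_x$ divided by the product of the weights of $E_x$. In that case $X$ is smooth at $x$ if and only if $m_x=1$.
\end{lemma}

\pf Identify the big cell around $x$ with $T_x\caB$, equivariantly for $T$. Choose $T$-stable complements $N$ to $T_x(Kx)$ in $T_x\caB$, and $\frm$ to the Lie algebra of the stabilizer in $\mathrm{Lie}\,K$. Put $Z=X\cap N$. The map $(\xi,z)\mapsto\exp(\xi)z$ identifies the germs of $\frm\times Z$ at $0$ and of $X$ at $x$. So it is enough to prove the corresponding assertions for $Z$.

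The weights of $N$ are restrictions of roots $-\alpha$ with both $\alpha$ and $\theta\alpha$ positive for $x$. They are negative on $\rho^\vee+\theta\rho^\vee$, so a cocharacter of $T$ contracts $N$ to $0$. Let $p:Z\to V=\bigoplus_{T'}T_0(Z^{T'})$ be the restriction of an equivariant linear projection. By the graded Nakayama lemma, $p$ embeds each $Z^{T'}$ in $V^{T'}$. If $p^{-1}(0)\neq\{0\}$, Borel's fixed point theorem on the weighted projectivization of $p^{-1}(0)$ gives a nonzero point fixed by some $T'$, which is impossible. Hence $p$ is finite and $\dim Z\leq\dim V$.

In case of equality $p$ is surjective. Finiteness gives $p^{-1}(V^{T'})=Z^{T'}$ as sets, so $Z^{T'}\simeq V^{T'}$. The formula for the multiplicity holds with $m_x=\deg p$. Since $V$ is normal, $m_x=1$ exactly when $p$ is an isomorphism, and this holds exactly when $Z$ is smooth at $0$. \qed

\medskip

Finally, suppose that $\deg_xX=d$ for all $x\in X^T$. Let $\frp$ be a prime ideal of $R$. The characters lying in $\frp$ are those trivial on some subtorus $S$. Assume that $Y=X^S$ is smooth. The localization theorem gives $H_T^\bullet(X\smallsetminus Y)_\frp=0$. Hence there is $c\in H_T^\bullet(Y)_\frp$ with
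\begin{equation}\label{e:c}
[X]=c\cap[Y],\qquad c|_x=\frac{e_x(X)}{e_x(Y)}=\frac{m_x}{\nu_x}\quad(x\in X^T),
\end{equation}
where $\nu_x$ is the product of the weights of $E_x$ that are nontrivial on $S$. In particular $c|_x$ is a unit of $R_\frp$.

\section{rational smoothness}\label{s:rs}

We work in the equivariant derived categories of $\caB$ \cite{BL}, and write $\Hom^\bullet$ for the sum of the morphisms of all degrees. Since $K$ is connected, $\Hom_K^\bullet$ injects into $\Hom_T^\bullet$. For an equivariant local system $\caL$ on an orbit $\caO$, normalize $\IC(\caO,\caL)$ to be $\caL$ in degree zero on $\caO$. Lusztig and Vogan \cite{LV} proved that its cohomology sheaves vanish in odd degrees. The same then holds for its Verdier dual. Consequently, if a $K$-equivariant complex $\caA$ has no odd cohomology sheaves, then
\begin{equation}\label{e:parity}
\Hom_K^{\mathrm{odd}}(\caA,\IC(\caO,\caL))=0 .
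\end{equation}
Indeed, filtering $\caB$ by orbits reduces this to the vanishing of the odd equivariant cohomology of an orbit with coefficients in an equivariant local system (compare \cite[\S2]{JMW}).

Let $\caF=\bigoplus_i\caF_i$ be the sum of the intersection complexes, with constant coefficients, of the irreducible components $X_i$ of $X$.

\begin{lemma}\label{l:free}
If $\caE$ is a finite sum of shifts of complexes $\IC(\caO,\caL)$, then $\Hom_T^\bullet(\caF,\caE)$ is a free $R$-module of finite rank.
\end{lemma}

\pf By the decomposition theorem, the functor $\Theta_\alpha=\pi_\alpha^*\pi_{\alpha*}$ preserves the class of such sums. It is self-adjoint up to shift. Choose ascents $\alpha_1,\dots,\alpha_k$ leading from a closed orbit $\iota:\caO_0\hookrightarrow\caB$ to the dense orbit of $X_i$. Then $\Theta_{\alpha_k}\cdots\Theta_{\alpha_1}\Q_{\caO_0}$ is the direct image of the constant sheaf under a generically finite map from a smooth projective variety onto $X_i$, so $\caF_i$ is a summand of it. Thus $\Hom_T^\bullet(\caF_i,\caE)$ is a graded summand of $H_T^\bullet(\caO_0,\iota^!\caE')$ for another sum $\caE'$ of the same kind.

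For each summand of $\caE'$, the cohomology sheaves of its $\iota^!$-restriction lie in degrees of one parity. They are constant, because $\caO_0\simeq\caB_K$ is simply connected. Since $H_T^\bullet(\caB_K)$ is even and free, the hypercohomology spectral sequence degenerates and its abutment is free. \qed

\medskip

Put $l=d-\dim\caB_K$ and
\[
h_X(t)=\sum_{\caO\subset X}t^{\,l(\caO)-r(\caO)}(t-1)^{r(\caO)},
\]
the sum being over $K$ orbits.

\begin{theorem}\label{t:rs}
For any $(G,\theta)$ and any $X$, the following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is rationally smooth.
\item[(b)] $\deg_xX=d$ for every $x\in X^T$.
\item[(c)] $h_X(t)=t^{\,l}h_X(t^{-1})$.
\item[(d)] $2\,\#\{\caO\subset X\mid r(\caO)=1\}=\sum_{\caO\subset X,\ r(\caO)=0}\,(l-2l(\caO))$.
\end{enumerate}
In particular, in equal rank $X$ is rationally smooth if and only if Springer's obstruction occurs at none of its closed orbits. In that case the right side of {\rm(d)} is $l$ times the number of closed orbits in $X$.
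\end{theorem}

\pf Assume (a). By Theorem \ref{t:borel} no locus of rank one is $D_1\cup D_2$. So they are all smooth, and the same theorem gives (b).

Now assume (b). There are canonical maps
\[
\Q_X\xrightarrow{\ a\ }\caF\xrightarrow{\ b\ }\D_X[-2d],
\]
where $\D_X$ is the dualizing complex, $b$ is dual to $a$, and $ba$ is the fundamental class. We must show that $a$ is an isomorphism. For a prime $\frp$ of $R$, call a map a \emph{$\frp$-isomorphism} if it is invertible in the category whose morphisms are $\Hom_T^\bullet(\cdot,\cdot)_\frp$. A map of degree zero has this property exactly when the identity of its cone is killed by an element outside $\frp$.

We first show that $ba$ is a $\frp$-isomorphism if $\frp$ has height at most one. The corresponding subtorus $S$ has codimension at most one. By Lemma \ref{l:deg}, $Y=X^S$ is smooth at its $T$-fixed points, and so it is smooth. By \eqref{e:c}, and ignoring shifts, $ba$ factors after localization as
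\[
\Q_X\longrightarrow\Q_Y\xrightarrow{\ c\ }\Q_Y\xrightarrow{\,[Y]\,}\D_Y\longrightarrow\D_X .
\]
The outer maps are $\frp$-isomorphisms, because their cones have endomorphism ring $H_T^\bullet(X\smallsetminus Y)$. The map $[Y]$ is invertible because $Y$ is smooth. The ring $\prod_{x\in X^T}R_\frp$ is an integral extension of $H_T^\bullet(Y)_\frp$, and $c$ is a unit in it. So $c$ is a unit too, which proves the claim.

Next consider $e=a(ba)^{-1}b$ in $\End_T^\bullet(\caF)_{(0)}$. It lies in $\End_T^\bullet(\caF)_\frp$ for every $\frp$ of height one. By Lemma \ref{l:free} the module $\End_T^\bullet(\caF)$ is free, so it is the intersection of these localizations and contains $e$. The annihilator of the cone of $ba$ is a homogeneous ideal, so $(ba)^{-1}$ has a homogeneous denominator and $e$ has degree zero. The $\caF_i[d]$ are distinct simple perverse sheaves, so $e$ acts on each $\caF_i$ by a scalar. The component of $a$ in $\caF_i$ is a nonzero element of $H_T^\bullet(\caB,\caF_i)$. This module is free, since duality identifies it with a shift of $\Hom_T^\bullet(\caF_i,\Q_\caB)$. The relation $ea=a$ therefore forces every scalar to be $1$. Thus $e=1$, and $a$ is a $(0)$-isomorphism.

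It remains to reach the orbits that contain no fixed point. Let $\caC$ be the $K$-equivariant cone of $a$. Since $\Q_X\to\mathcal{H}^0\caF$ is injective, $\caC$ has no odd cohomology sheaves. Suppose $\caC\neq0$. Choose an orbit $\caO$ open in its support, and let $\caL=\mathcal{H}^n(\caC|_\caO)$ be the top nonzero cohomology sheaf. Put $\caE=\IC(\caO,\caL)[-n]$, and let $\iota$ be the inclusion of the closed set $\operatorname{supp}\caC\smallsetminus\caO$. Off this set there is a nonzero truncation map $\caC\to\caE$. It extends to $\caB$, because $\Hom_K^1(\iota_*\iota^*\caC,\caE)=0$ by \eqref{e:parity}. The composite $\caF\to\caC\to\caE$ is nonzero, because $\Hom_K^{-1}(\Q_X,\caE)=0$, again by \eqref{e:parity}. But a nonzero element of $R$ kills the identity of $\caC$. So this composite is a nonzero torsion element of $\Hom_T^\bullet(\caF,\caE)$, contrary to Lemma \ref{l:free}. Hence $\caC=0$, and (b) implies (a).

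For (c) and (d), let $P_Y(t)$ denote the virtual Poincar\'e polynomial, normalized by $P_\C=t$. Let $M$ be the diagonalizable part of the stabilizer of a point of $\caO$. The deck transformations of $K/M^0\to K/M$ are right translations by elements of the connected group $Z_K(M^0)$, so they act trivially on cohomology. Hence $P_{K/M}=P_K/(t-1)^{s(\caO)}$. The fibers of $K/M\to\caO$ are affine spaces. It follows that $P_X=P_{\caB_K}h_X$.

The complement of $\bigcup X^{T'}$ in $X$ is a finite disjoint union of varieties of the form $Y\times(\C^\times)^2$. Therefore $P_X(1)=\#X^T$ and $P_X'(1)=\sum_{T'}P_{X^{T'}}'(1)$. Each locus $Y$ of rank one satisfies $2P_Y'(1)=\sum_{x\in Y^T}\dim T_xY$. For smooth $Y$ this follows from Poincar\'e duality, and for $D_1\cup D_2$ both sides are $14$. Consequently
\[
\sum_{x\in X^T}(\deg_xX-d)=2P_X'(1)-dP_X(1)=P_{\caB_K}(1)\bigl(2h_X'(1)-l\,h_X(1)\bigr).
\]
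The right side vanishes exactly when (d) holds, and the terms on the left are nonnegative. So (b) and (d) are equivalent. Finally, (a) implies (c) by Poincar\'e duality, and (c) implies (d) by differentiation at $t=1$. \qed

\medskip

Since $X$ may be reducible, no separate discussion of isogeny is needed. The theorem applies as it stands to orbits of disconnected symmetric subgroups, including those in \cite[Example 5.1]{MT}.

\section{smoothness}\label{s:smooth}

If $X$ is rationally smooth, the integers $m_x$ are defined, and $X$ is smooth exactly when they all equal one.

\begin{lemma}\label{l:m}
Let $X$ be rationally smooth, and let $S\subset T$ be a subtorus such that $X^{S'}$ is smooth for every subtorus $S'\subset S$ of codimension at most one. Let $Y$ be a connected component of $X^S$. Then $m_x$ is constant on $Y^T$. It equals one if $X$ is smooth at some point of $Y$.
\end{lemma}

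\pf Let $\caN$ be the sum of the normal bundles of $Y$ in the $X^{S'}$, over all $S'$ of codimension one in $S$. The product $\nu$ of the $S$-weights on a fiber of $\caN$ is independent of the fiber. The fiber at $x\in Y^T$ is $E_x/T_xY$, so $\nu_x|_S=\nu$.

Apply \eqref{e:c} with $\frp$ the kernel of $R\to H_S^\bullet(\mathrm{pt})$, and restrict from $T$ to $S$. The class $c$ then has the same restriction $c_0$ to every point of $Y$, with $c_0$ in the fraction field of $H_S^\bullet(\mathrm{pt})$. Thus $m_x=c_0\nu$ for all $x\in Y^T$. If $X$ is smooth at $y\in Y$, then $\caN_y=T_yX/T_yY$, and the self-intersection formula on the smooth part of $X$ gives $c_0\nu=1$. \qed

\begin{theorem}\label{t:smooth}
For any $(G,\theta)$, the variety $X$ is smooth if and only if it satisfies the conditions of Theorem \ref{t:rs} and all its loci of rank two are smooth.
\end{theorem}

\pf The conditions are clearly necessary. For the converse we use induction on $\dim T$, and may assume $\dim T\geq3$. We may also assume that $X$ is connected, and so is the closure of an orbit $\caO$. By Theorem \ref{t:borel} and the inductive hypothesis for the derived group of $Z_G(S)$, the variety $X^S$ is smooth for every nontrivial subtorus $S$. So Lemma \ref{l:m} applies whenever $\dim S\geq2$. Taking $S=T'$ shows that $m_x$ is constant along $T$-stable curves, and hence on $X^T$. By the lemma again, it suffices to find an orbit $\caO_1$ of smooth points of $X$ with $s(\caO_1)\geq2$.

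If $s(\caO)\geq2$ we take $\caO_1=\caO$. If $s(\caO)=0$, then $\theta_\caO=-1$ and $X=\caB$. So assume $s(\caO)=1$.

Call an orbit with $s=1$ \emph{good} if its closure contains an orbit $\caO_1$ of codimension one with $s(\caO_1)\geq2$. Suppose $\caO$ is good, and choose $y\in\caO_1$ fixed by a two-dimensional subtorus $S\subset T$. As in Lemma \ref{l:deg}, the germ of $X$ at $y$ is the product of a representation of $S$ and an $S$-stable curve. The curve has one branch, by rational smoothness, so a nontrivial subtorus $S'$ fixes it pointwise. Since $X^{S'}$ is smooth, so is the curve. Thus $X$ is smooth along $\caO_1$, as required.

We make two observations about an arbitrary orbit $\caO$ with $s(\caO)=1$.

(i) If $\caO$ has a real simple root $\alpha$, it is good. Indeed, any other orbit in $\pi_\alpha^{-1}\pi_\alpha(\caO)$ has codimension one and $s=2$.

(ii) If $\alpha$ is a complex ascent of $\caO$ and $\caO'=s_\alpha\cdot\caO$ is good, then $\caO$ is good. To see this, let $\caO_1'$ be the orbit witnessing that $\caO'$ is good. It is neither $\caO$ nor $\caO'$, so $\pi_\alpha(\caO_1')$ lies in the boundary of $\pi_\alpha(\caO)$ and has dimension $\dim\caO-1$. Some orbit $\caO_1$ in the boundary of $\caO$ maps onto $\pi_\alpha(\caO_1')$. It must have dimension $\dim\caO-1$ and finite fibers. A torus fixing a point of $\caO_1'$ then fixes a point of $\caO_1$, so $s(\caO_1)\geq2$.

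Call an orbit with $s=1$ \emph{special} if it has no real simple root and no complex ascent. Let $\caO$ be special. The involution $-\theta_\caO$ is a reflection. If no simple root were imaginary, it would be a diagram automorphism fixing no node, and $G$ would have rank two. So $-\theta_\caO=s_\alpha$ for a simple root $\alpha$, and $\alpha$ is adjacent to every other simple root. In type $A_3$ this would make $\theta$ outer, with $\dim T=2$. Hence $G$ has type $B_3$, $C_3$ or $D_4$, and $\alpha$ is the middle node.

We claim, by descending induction on dimension, that every orbit $\caO$ with $s=1$ is good or special. By (i) and (ii), we need only consider an orbit with a complex ascent $\beta$ such that $s_\beta\cdot\caO$ is special. Then $-\theta_\caO$ is the reflection in $s_\beta\alpha$, with $\alpha$ the middle node. If $\alpha$ and $\beta$ have different lengths, then $\alpha$ is real for $\caO$, and (i) applies. Otherwise $\alpha$ is a complex ascent of $\caO$, and $s_\alpha\cdot\caO$ has involution $-s_\beta$. Another end node is real for this orbit, so (i) and (ii) apply.

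It remains to exclude the case in which the dense orbit $\caO$ of $X$ is special. We may take $G$ simply connected, so that $K=G^\theta$. The middle node $\alpha$ has a neighbor $\beta$ of the same length. Since $\beta+\theta_\caO\beta=-\alpha$, the root $\alpha$ is noncompact. Thus $s_\alpha\cdot\caO$ has involution $-1$ and is open, and $G_\R$ is locally isomorphic to $\SO(4,3)$, $\Sp(6,\R)$ or $\SO(4,4)$. At a point of the open orbit, the element $\beta^\vee(-1)$ of the stabilizer interchanges the two omitted points in the fiber of $\pi_\alpha$. So $\caO$ is the only orbit of codimension one with ascent $\alpha$.

In the standard representation, $\theta$ is conjugation by an involution $\tau$ with eigenspaces $V_\pm$, and $K$ preserves the symmetric form $\langle u,\tau v\rangle$. Consider the isotropic flags $F_\bullet$ for which this form is degenerate on the plane $F_2$. They form a divisor, each component of which has $\alpha$ as its only ascent. So this divisor is $X$.

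In the orthogonal cases take $\dim V_+=4$ and a fixed point $x$ with $F_2\subset V_+$. Along any $T$-stable curve of $\caB$ through $x$, the plane $F_2$ retains a nonzero vector of $V_+$, which lies in the radical of the form on $F_2$. Hence $\deg_xX=\dim\caB>d$, contrary to hypothesis. In the symplectic case, consider the flags in $X$ with $F_2$ inside a fixed $T$-stable symplectic subspace $\C^4$. Near $V_+\cap\C^4$ such planes are graphs of symmetric $2\times2$ matrices of determinant zero. So $X$ has a singular locus of rank two, again contrary to hypothesis. \qed

\begin{cor}\label{c:list}
Let $G_\R$ be simple and noncompact. Every rationally smooth $K$ orbit closure is smooth if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $G$ is simply laced, and $G_\R$ is complex or of equal rank;
\item[(b)] $G_\R$ is locally isomorphic to $\SL(3,\R)$, $\SU^*(2n)$, $\SO(n,1)$, $\Sp(p,q)$, $E_{6(-26)}$ or $F_{4(-20)}$.
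\end{enumerate}
\end{cor}

\pf All orbit closures are smooth when $\dim T=1$. There are ten noncompact simple groups with $\dim T=2$. For $\SL(3,\C)$, $\SU(2,1)$, $\Sp(1,1)$ and $\SU^*(4)$, all orbit closures are smooth. Each of the other six has a singular, rationally smooth one. For the complex groups of types $B_2$ and $G_2$ this is well known. For $\SL(4,\R)$, $\SL(5,\R)$ and $\Sp(4,\R)$, take a component of the divisor where the invariant symmetric form degenerates on $F_2$; its transverse singularity is $\C^2/\{\pm1\}$. For split $G_2$ see Example \ref{e:g2}.

The groups in (a) and (b) are exactly those for which none of these six occurs as the derived group of some $Z_G(S)$. For them Theorem \ref{t:smooth} applies. Otherwise take such a $Z_G(S)$, a $\theta$-stable parabolic $P$ with this Levi factor, and a singular, rationally smooth orbit closure $Y$ in its flag variety. Then $K\times^{K\cap P}Y\subset\caB$ is an orbit closure with the same singularities. \qed

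\section{groups of equal rank}\label{s:equal}

From now on $T$ is maximal in $G$ and $X$ is irreducible. Call $X$ \emph{parabolic} if $X=\pi_J^{-1}(Q)$ for some $J$ and some closed orbit $Q\subset\caP_J$. These smooth varieties are the supports of derived functor modules that appear in \cite{MT}.

A fixed point $x$ corresponds to a positive system $\Delta_x^+$ in the root system $\Delta$ of $T$. Each root $\alpha$ gives a $T$-stable curve joining $x$ to $s_\alpha x$. For $x\in X^T$, let $\Gamma_x$ be the set of noncompact roots whose curve lies in $X$. For $\alpha\in\Gamma_x$, we call the passage from $x$ to $s_\alpha x$ a \emph{move along $\alpha$}. The curves of compact roots always lie in $X$, and $\Gamma_{wx}=w\Gamma_x$ for $w$ in the Weyl group $W_K$ of $K$.

Suppose $X$ is rationally smooth. A plane $\Pi$ spanned by roots determines a locus of rank two through $x$, which is a rationally smooth orbit closure. The value of $l$ on its dense orbit is the number of positive roots in $\Gamma_x\cap\Pi$. For $\alpha\in\Gamma_x\cap\Pi$ positive, we obtain three rules.
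\begin{enumerate}
\item[(R1)] If $\alpha$ is not simple in $\Delta_x^+\cap\Pi$, then $\Gamma_x\cap\Pi$ spans $\Pi$. This follows from \eqref{e:length}, applied to the orbit of a general point on the curve of $\alpha$, whose involution is $s_\alpha$.
\item[(R2)] A move along $\alpha$ preserves the cardinality of $\Gamma_x\cap\Pi$. Hence it preserves the span of $\Gamma_x$.
\item[(R3)] If the locus is parabolic, a move along $\alpha$ preserves the set of positive noncompact roots in $\Pi\smallsetminus\Gamma_x$, and so preserves $\Gamma_x\cap\Pi$. Indeed, $x$ and $s_\alpha x$ lie over the same parabolic subalgebra, and these are the noncompact roots of its nilradical.
\end{enumerate}
An orbit closure with $l\leq1$ is parabolic. Unless $\Pi$ has type $\Sp(4,\R)$ or split $G_2$, it contains at most two positive noncompact roots, so its locus is always parabolic.

Call a rationally smooth $X$ \emph{full} if $\Gamma_x$ spans the same space as $\Delta$. By (R2) this does not depend on $x$.

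\begin{lemma}\label{l:full}
If $X$ is rationally smooth, then $X=K\times^{K\cap P}Y$, where $P$ is a $\theta$-stable parabolic with Levi factor $L\supset T$, and $Y$ is a full rationally smooth orbit closure in the flag variety of $L$.
\end{lemma}

\pf Fix $x\in X^T$ and let $U$ be the span of $\Gamma_x$. By (R1), the reflections in $\Gamma_x$ preserve $\Delta_x^+\smallsetminus U$. So the sum of these roots is orthogonal to $U$. Hence the half sum $\rho_x$ of $\Delta_x^+$ takes the value $1$ on the simple coroots of $\Delta_x^+\cap U$, which are therefore simple for $\Delta_x^+$. Thus $\Delta\cap U$ is the root system of the Levi factor $L$ of a parabolic $P$ containing the Borel subgroup of $x$.

Let $Y$ be the component through $x$ of the fixed points in $X$ of the connected center of $L$. It is rationally smooth and full, of dimension $\dim\caB_{K\cap L}+\frac12\#\Gamma_x$. So the subvariety $K\times^{K\cap P}Y$ of $X$ has dimension $\dim\caB_K+\frac12\#\Gamma_x=d$. \qed

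\begin{theorem}\label{t:ade}
Suppose $G_\R$ has equal rank, and that each noncompact simple factor is simply laced or is locally isomorphic to $\Sp(p,q)$, $\SO(2n,1)$ or $F_{4(-20)}$. For $X=\overline{\caO}$ the following are equivalent:
\begin{enumerate}
\item[(a)] $X$ is rationally smooth;
\item[(b)] $X$ is smooth;
\item[(c)] $X$ is parabolic;
\item[(d)] no ascent of $\caO$ occurs in a reduced expression for $\theta_\caO$.
\end{enumerate}
\end{theorem}

\pf The hypothesis says that no plane has type $\Sp(4,\R)$ or split $G_2$, and it passes to Levi factors. To show that (a) implies (c), it is enough by Lemma \ref{l:full} to show that a full $X$ equals $\caB$. Let $W'$ be generated by the reflections in $\Gamma_x$. By (R3), a noncompact root in $\Delta_x^+\smallsetminus\Gamma_x$ is positive for $wx$ for every $w\in W'$. But $\sum_{w\in W'}w\rho_x=0$, because $\Gamma_x$ spans. So there is no such root, and $d=\deg_xX=\dim\caB$. Clearly (c) implies (b), and (b) implies (a).

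The orbit $\pi_J(\caO)$ is closed exactly when it consists of $\theta$-stable parabolics, that is, when $\theta_\caO\in W_J$. The variety $X$ is a union of fibers of $\pi_J$ exactly when $J$ contains no ascent. So (c) and (d) are equivalent. \qed

\medskip

The translates of $\pi_J^{-1}(Q)$ by $G^\theta$ are equal or disjoint. Hence, for these groups and in any isogeny class, the closure of a $G^\theta$ orbit is rationally smooth, or smooth, exactly when its components satisfy Theorem \ref{t:ade}.

\section{$\Sp(2n,\R)$}\label{s:sp}

Write $\C^{2n}=V_+\oplus V_-$ for the Lagrangian eigenspaces of $\tau$, and let $e_1,\dots,e_n$ be the weights of $V_+$. A fixed point $x$ amounts to an ordering of the indices together with a sign for each. The noncompact roots are $\pm(e_a+e_b)$ and $\pm2e_a$. So we regard $\Gamma_x$ as a graph on the indices, with \emph{edges} $ab$ for $a\neq b$, and with \emph{loops}. A move along a loop changes the sign of its index. A move along $ab$ interchanges the positions of $a$ and $b$; it keeps their signs if they are opposite and reverses both if they are equal.

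The plane of a pair $\{a,b\}$ has type $\Sp(4,\R)$. The eleven orbit closures of that group, and their graphs, are as follows.
\begin{center}
\begin{tabular}{l|l}
closed orbits (four) & empty\\
$F_1\subset V_\pm$ (two) & a loop at the later index\\
$F_2$ meets both $V_+$ and $V_-$ & the edge; the signs are opposite\\
the \emph{quadric} $\langle F_1,\tau F_1\rangle=0$ & the edge and a loop at the later index\\
the \emph{cones} $F_2\cap V_\pm\neq0$ (two) & if both signs are $\pm$: two loops;\\
 & if they are opposite: the edge and a loop at $\mp$\\
the flag variety & the edge and two loops
\end{tabular}
\end{center}
Only the cones are singular. The next lemma will also be used for $\SO(2p,2q+1)$.

\begin{lemma}\label{l:unique}
Let $G$ be classical. Suppose that two rationally smooth orbit closures $X$ and $X'$ share a fixed point $x$ and have the same $\Gamma_x$. If neither has a cone among its loci of rank two, or neither has a quadric, then $X=X'$.
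\end{lemma}

\pf A locus of rank two is determined by $x$ and $\Gamma_x$, except that a cone and the quadric may have the same graph at $x$. So $X$ and $X'$ have the same loci through $x$, and hence the same $\Gamma$ at each adjacent fixed point. Continuing, they have the same fixed points and curves. By Theorem \ref{t:rs}, $X\cup X'$ is rationally smooth. It is connected, so it is irreducible. \qed

\medskip

In Lemma \ref{l:full}, the real form of $L$ is a product of unitary groups and one group $\Sp(2m,\R)$. The variety $Y$ is a corresponding product, and its factors are whole flag varieties, except possibly the last when $m\geq2$. So the following theorem completes the classification.

\begin{theorem}\label{t:sp}
For $\Sp(2n,\R)$ with $n\geq2$, the full rationally smooth orbit closures are $\caB$ and the varieties of isotropic flags defined by one of the following conditions:
\begin{enumerate}
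\item[(a)] $\langle F_1,\tau F_1\rangle=0$;
\item[(b)] $F_{n-1}$ lies in a $\tau$-stable Lagrangian $M$ with $\dim(M\cap V_+)=k$, where $1\leq k\leq n-1$;
\item[(c)] $\dim(F_n\cap V_+)\geq k$ and $\dim(F_n\cap V_-)\geq n-1-k$, where $0\leq k\leq n-1$.
\end{enumerate}
Those in {\rm(a)} and {\rm(b)} are smooth, and those in {\rm(c)} are singular.
\end{theorem}

\pf We first examine the varieties listed. The variety (a) is pulled back from a smooth quadric, and its graph lacks only the loop at the first index. In (b), the subspace $F_{n-1}$ projects onto $M\cap V_+$ or onto $M\cap V_-$, and either of these determines $M$. So $M$ is a regular function of $F_{n-1}$, and the variety is a tower of smooth bundles over a Grassmannian. Its graph is complete bipartite, according to whether $e_a$ or $-e_a$ is a weight of $M$, with one loop at the last index. In (c), the slices at the two closed orbits of Lagrangians consist of the symmetric matrices of rank at most one, of sizes $k+1$ and $n-k$. These are $\C^{k+1}/\{\pm1\}$ and $\C^{n-k}/\{\pm1\}$. Both are rationally smooth, and at least one is singular. The graph joins all pairs of opposite sign. It has loops at all indices of sign $+$ if there are $k+1$ of them, and at all indices of sign $-$ otherwise. Each of these varieties is connected and full.

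Now let $X$ be full and rationally smooth. By (R3), a move along $ab$ changes no edge, and no loop outside $\{a,b\}$. A move along the loop at $a$ changes no edge away from $a$. If $ab$ and $bc$ are edges, the moves along $ab$, $bc$, $ab$ lead from $x$ to its image under the transposition $(ac)\in W_K$. So $(ac)$ preserves the set of edges. It follows that, apart from loops, each component of $\Gamma_x$ is complete or complete bipartite. By the table, an edge between unlooped indices joins opposite signs. So a component without loops is bipartite, and its roots do not span. By fullness, every component has a loop.

Suppose first that $X$ has no cone locus. By the table, the looped indices are pairwise adjacent and occupy the last positions. So $\Gamma_x$ is connected. Moves along edges can put the indices in any order, and they preserve the number of loops.

If $\Gamma_x$ is complete, at most one index is unlooped. For if there were two, then $n\geq3$, the moves along edges would generate the Weyl group of type $D_n$, and we could give the first two indices equal signs. So $\Gamma_x$ is the graph of $\caB$ or of (a). If $\Gamma_x$ is not complete, move two nonadjacent indices to the last two positions. This shows that there is just one loop. The unlooped indices now form a connected bipartite graph, whose sides must have opposite signs. So we have the graph of (b). In each case Lemma \ref{l:unique} identifies $X$.

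Suppose now that $X$ has a cone locus. Choose $x$ with a \emph{cone edge} $ab$, meaning an edge whose pair has a cone as its locus. Let $\lambda_i\in\{0,1\}$ record whether $i$ is looped at $x$, so that $\lambda_a\neq\lambda_b$. A move along an edge interchanges the states of its two ends if its locus is the quadric, and changes nothing otherwise.

Let $bc$ be another edge, and move along $ab$, $bc$, $ab$. The first move changes nothing. The index $c$ must end in state $\lambda_a$, and only the second move can affect it. Since $\lambda_b\neq\lambda_a$, we conclude that $\lambda_c=\lambda_a$ and that the second move changes nothing. The final states are then the initial ones, so the third move changes nothing either, and it is along a cone edge. The transposition $(ac)$ carries its curve to that of $bc$ at $x$. So $bc$ is a cone edge. Thus all edges in the component of $ab$ are cone edges. This component is complete bipartite, its sides have opposite signs, and exactly one side is looped.

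Say $a$ is looped. Suppose another component contains a looped index $c$. The pair $\{b,c\}$ shows that $c$ comes after $b$, and the locus of $\{a,c\}$ is a cone. After a move along the loop at $a$, the index $b$ is looped, $c$ is not, and $bc$ is still not an edge. So $b$ comes after $c$, which is absurd. Hence $\Gamma_x$ is connected, and it is the graph at $x$ of a variety in (c).

Consider finally the fixed points that have a cone edge, or that have all loops and no edges. By what we have shown, no quadric locus passes through such a point. By the table and the description of $\Gamma_x$ just obtained, every move from such a point leads to another. So $X$ has no quadric locus. The same applies to the varieties in (c), which have cone loci by Theorem \ref{t:smooth}. Lemma \ref{l:unique} completes the proof. \qed

\section{$\SO(2p,2q+1)$}\label{s:so}

Let $n=p+q$, $\dim V_+=2p$ and $\dim V_-=2q+1$. We use the letters $a,a'$ for the $p$ indices belonging to $V_+$, and $b,b'$ for the $q$ indices belonging to $V_-$. The noncompact roots are the short roots $\pm e_a$ and the long roots $\pm e_a\pm e_b$, and we count them up to sign. At a fixed point let $f_i=\pm e_i$ be the weights of $F_n$. We call $f_a-f_b$ the \emph{difference} and $f_a+f_b$ the \emph{sum}. Under the local isomorphism of $\Sp(4,\R)$ with $\SO(2,3)$, the table for a pair $\{a,b\}$ becomes the following, where $v$ spans one of the two isotropic lines of $V_+$.
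\begin{center}
\begin{tabular}{l|l}
closed orbits & empty\\
$v\in F_2$ & the difference\\
$F_1\subset V_-$ & the short root; $b$ comes before $a$\\
the quadric $F_2\cap V_-\neq0$ & the short root and the difference\\
the cones $F_1\perp v$ & if $a$ comes first: both long roots;\\
 & if $b$ comes first: the short root and one long root\\
the flag variety & all three roots
\end{tabular}
\end{center}
Rule (R1) has two consequences when $a'$ comes after $a$.
\begin{enumerate}
\item[(S1)] If $e_a\in\Gamma_x$, then $e_{a'}\in\Gamma_x$.
\item[(S2)] If both long roots of $\{a,b\}$ are in $\Gamma_x$, then so are both long roots of $\{a',b\}$.
\end{enumerate}
For (S2), use the decompositions $f_a+f_b=(f_a\mp f_{a'})+(f_b\pm f_{a'})$ if $a'$ comes after $b$. Otherwise use the first of them together with $f_a-f_b=(f_a-f_{a'})+(f_{a'}-f_b)$.

As before, Lemma \ref{l:full} and Theorem \ref{t:ade} reduce the classification to full closures with $p,q\geq1$.

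\begin{theorem}\label{t:so}
For $\SO(2p,2q+1)$ with $p,q\geq1$, the full rationally smooth orbit closures are $\caB$ and the varieties of isotropic flags defined by one of the following conditions:
\begin{enumerate}
\item[(a)] $\dim(F_k\cap V_-)=q$, where $q<k\leq n$;
\item[(b)] only when $p=1$: $F_k\perp v$, where $1\leq k\leq q$ and $v$ spans an isotropic line of $V_+$.
\end{enumerate}
Those in {\rm(a)} are smooth, and those in {\rm(b)} are singular.
\end{theorem}

\pf In (a), the subspace $F_k\cap V_-$ is maximal isotropic in $V_-$, and the quotient of $F_k$ by it is an arbitrary isotropic $(k-q)$-plane in a space of dimension $2p+1$. So the variety is smooth and connected. At a fixed point every $b$ is among the first $k$ indices, and $\Gamma_x$ consists of all the $e_a$ and the differences among the first $k$ indices.

The variety (b) is a Schubert variety, smooth where $v\notin F_k$. Near a point with $v\in F_k$, we have $F_k=F'\oplus\C(v+u)$, where $F'=F_k\cap V_-$ and $u$ is an isotropic vector of $(F'^\perp\cap V_-)/F'$. The transverse singularity is thus a quadric cone in $2(q-k)+3$ variables. It is rationally smooth because this number is odd. At a fixed point with $v\in F_k$, the set $\Gamma_x$ consists of the difference for each $b$ among the first $k$ indices, and both long roots for every other $b$. Both (a) and (b) are full.

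Now let $X$ be full and rationally smooth. Call $a$ and $b$ \emph{adjacent} if $\Gamma_x$ contains a long root of $\{a,b\}$. By (R3) and the table, a move along such a root changes nothing outside the plane of $\{a,b\}$, and changes nothing at all unless the locus of $\{a,b\}$ is a cone. If two indices have a common neighbor, through roots $\alpha$ and $\alpha'$, then the moves along $\alpha,\alpha',\alpha$ effect a signed transposition of the two indices, which lies in $W_K$.

Suppose first that $X$ has no cone locus. Then these signed transpositions preserve $\Gamma_x$. So within a component of the adjacency graph, all pairs $\{a,b\}$ carry the same number of long roots, and either all or none of the $e_a$ lie in $\Gamma_x$. A component without short roots carries only differences, which do not span. By fullness every $e_a$ lies in $\Gamma_x$, and no $b$ is isolated.

If $a$ and $b$ lie in different components, then $b$ comes before $a$, by the table. Moves along long roots permute the positions within each component arbitrarily. Hence a single component contains every $b$, and it occupies the first $k$ positions for some $k>q$. If its pairs carry two long roots, then $k=n$ by (S2), and $X=\caB$. If they carry one, it is the difference, and $X$ is the variety (a) by Lemma \ref{l:unique}.

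Suppose now that $X$ has a cone locus. Choose $x$ and a pair $\{a,b\}$ with both long roots in $\Gamma_x$ but $e_a\notin\Gamma_x$. Let $\alpha$ be one of these long roots. We claim that no $a'\neq a$ is adjacent to $b$. If one is, through $\alpha'$, move along $\alpha,\alpha',\alpha$. At the end $\{a',b\}$ carries both long roots and no short one, and only the middle move affects this pair. By the table, at $x$ it carries $e_{a'}$ and exactly one long root. Then $a'$ comes after $a$ by (S1), which contradicts (S2). This proves the claim.

By the claim and (S2), $a$ is the last of the indices of $V_+$. By (S1), $\Gamma_x$ contains no short root. So each adjacent pair carries either the difference alone or both long roots. In the second case the preceding argument applies to that pair. It is therefore $\{a,b'\}$ for some $b'$, and $b'$ has no other neighbor.

By fullness each component contains a pair of the second kind, so the adjacency graph is connected. If $p>1$, then $a$ and some $a'\neq a$ have a common neighbor $b'$, and both pairs carry the difference alone. Moves along these differences do not change $\Gamma_x$. So $\Gamma_x$ is invariant under a signed transposition of $a$ and $a'$, contrary to the claim. Hence $p=1$.

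Let $I$ consist of $a$ and those $b'$ for which $\{a,b'\}$ carries the difference alone, and put $k=\#I\leq q$. Moves along these differences permute $I$ arbitrarily without changing $\Gamma_x$, and by the table $a$ always precedes the indices outside $I$. So $I$ occupies the first $k$ positions, and we may assume that $a$ is first. Then $\Gamma_x$ is as for the variety (b), and it has $2n-k-1$ positive roots. One of them is the sum of the weights in positions $1$ and $k+1$, whose reflection has length $4n-2k-3$. By \eqref{e:length}, the orbit of a general point on its curve has $l=2n-k-1$. This orbit is therefore dense both in $X$ and in the variety (b). \qed

\medskip

For a disconnected symmetric subgroup of the groups in the last two sections, an orbit closure is rationally smooth exactly when its components appear in the classification and are pairwise disjoint. Disjointness can fail, as it does for the two cones of $\Sp(4,\R)$. This is the source of the dependence on isogeny noted in \cite{MT}.

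\section{examples}\label{s:examples}

\begin{example}
For $\SU(2,2)$, the number $r(\caO)$ counts the pairs of equal numbers in the clan of $\caO$. Let $X$ be the closure of the orbit $(1,+,-,1)$, so that $l=3$. From \cite[Figure 1]{MT}, it contains five closed orbits, eight orbits with $r=1$, and one with $r=2$. Since $2\cdot8\neq3\cdot5$, it is not rationally smooth. Here $h_X(t)=t^3+2t^2+t+1$.
\end{example}

\begin{example}\label{e:g2}
Let $G_\R$ be split of type $G_2$, with short simple root $\alpha$ and long simple root $\beta$. Let $\caO_0$ be the closed orbit for which $\alpha$ is compact, and let $X$ be the closure of $s_\alpha\cdot(s_\beta\cdot\caO_0)$. It has $l=2$. It consists of the three closed orbits and three orbits with $r=1$, so it is rationally smooth by Theorem \ref{t:rs}(d).

The variety $X$ is a $\mathbb{P}^1$-bundle over $\pi_\alpha(X)$. The normal space to $\pi_\alpha(\caO_0)$ in $\caP_\alpha$ is the irreducible four-dimensional representation of the subgroup $\SL(2,\C)$ of $K$ attached to $\alpha$. If $\pi_\alpha(X)$ were smooth, its tangent space would give a two-dimensional subrepresentation. So $X$ is singular, as was needed in Corollary \ref{c:list}.
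\end{example}

\end{document}
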